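\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{times}

\newtheorem*{theorem_nonumber}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Recognition of Totally Unimodular Matrices\\ in Deterministic Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides whether an $m\times n$ matrix is totally unimodular in
$O(mn\log^{8}(m+n))$ time. This is optimal up to the logarithmic factor, and it improves the bound $O((m+n)^3)$ obtained by
Truemper in 1990. As in the theory of bridges, a separation is located through a cocircuit that crosses it, and many pieces
are split off at once. We show that a number of searches linear in the rank is enough, and that each search takes time
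nearly linear in $m+n$ once the two halves of the matrix have been decomposed.
\end{abstract}

\section{Introduction}\label{sec_intro}
Tutte's theory of bridges~\cite{Tutte59,Tutte60} decides whether a binary matroid is graphic by deleting a cocircuit and
examining the pieces that result. Papalamprou and Pitsoulis~\cite{PP} extended the method to binary signed-graphic matroids,
a subclass of the regular matroids. They split such a matroid along one cocircuit into components which, with a single
exception, are graphic. Here we consider all regular matroids, in order to determine the complexity of testing
total unimodularity up to logarithmic factors. Recall that a matrix is \emph{totally unimodular} if all its square
submatrices have determinant $0$ or $\pm1$, the property behind the integrality theorem of Hoffman and Kruskal~\cite{HK}.
Our main result is the following.
\begin{theorem_nonumber}[Recognition]
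There is a deterministic algorithm which, in $O(mn\log^8(m+n))$ time, decides:
\begin{itemize}
\item[(i)] whether the matroid represented by $[I\,|\,A]$ is regular, for an $m\times n$ binary matrix $A$, and
\item[(ii)] whether an $m\times n$ integer matrix is totally unimodular.
\end{itemize}
\end{theorem_nonumber}
\noindent
For $m,n\ge2$ every deterministic test must read all $mn$ entries in the worst case, because the all-ones matrix is totally
unimodular and ceases to be so when any one entry is negated.

Polynomial tests became available with the decomposition theorem of Seymour~\cite{Seymour}. The bound $O((m+n)^5)$ of
Cunningham and Edmonds was lowered to about $(m+n)^{4.5}$ by Bixby, Cunningham and Rajan, and then to $O((m+n)^3)$ by
Truemper~\cite{Truemper90}; see~\cite{WT} for this history and for an implementation. As far as we know, Truemper's bound
is still the best in the literature. Faster tests are known in special cases. Graphic matrices are recognized in almost
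linear time~\cite{BW,Fujishige}, and the recent work of Choi, Korhonen and Oum~\cite{CKO} gives quadratic time when the
branch-width is bounded. In general the obstacle is the search for $3$-separations.

Our argument resembles the plan of~\cite{PP} in three places. Theorem~\ref{th_decomposition} splits
off a whole system of bridges at once and characterizes regularity by the components and one exceptional piece. Our bridges
are $3$-separating sets, and they are found in Lemma~\ref{lem_digraph} by eliminating a fundamental cocircuit that crosses
them; Bixby and Cunningham~\cite{BC} located $2$-separations through cocircuits in a similar way. Finally,
Lemma~\ref{lem_graphic} uses repeated deletion of a cocircuit to compress a graphic matrix.

Several ideas have known origins. Testing a separation by propagation from a few elements goes back
to~\cite{Seymour,Truemper90}. Small families of starting points were used for $2$-joins by Charbit, Habib, Trotignon and
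Vu\v{s}kovi\'c~\cite{CHTV}. Describing all minimum cuts as the closed sets of a digraph is due to Picard and
Queyranne~\cite{PQ}, and searching a graph through a partition into complete bipartite subgraphs to Feder and
Motwani~\cite{FM}. The main new points are that a linear number of starting points suffices (Lemma~\ref{lem_seeds}), and that
the decompositions of the two halves of a matrix compress it well enough to treat each of them in nearly linear time.

Section~\ref{sec_prelim} collects the facts that we need about binary and regular matroids, and introduces rectangle
partitions. Section~\ref{sec_decomposition} contains the decomposition theorem and shows how to find the bridges that it
requires. In Section~\ref{sec_recognition} these results are assembled into the algorithm of Theorem~\ref{th_main}.

\section{Preliminaries}\label{sec_prelim}
For undefined terms we refer to~\cite{Oxley,Truemper98}. Running times refer to a random access machine with words of
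logarithmic length.

\subsection{Binary Matroids}
Let $A$ be a binary matrix with row set $B$ and column set $E-B$, and let $M$ be the matroid on $E$ represented by
$R=[I\,|\,A]$. We call $A$ a \emph{standard matrix} and $R$ a \emph{full matrix} of $M$, and we write $r=|B|$ and $N=|E|$.
The elements of $B$ are called \emph{rows} and the others \emph{columns}. The \emph{fundamental graph} $\Gamma$ is the
bipartite graph on $E$ whose edges are the ones of $A$. We also write $\Gamma$ for its $E\times E$ adjacency matrix over
$\F$. Elements are identified with their vectors in $\F^B$, so a simple binary matroid is a set of nonzero vectors. The
span of $X$ is denoted by $\spn{X}$.

For $X\subseteq E$, let $H(X)\subseteq\F^B$ be spanned by the projections of the vectors of $E-X$ to the coordinates in
$B\cap X$. Then $\spn{E-X}=H(X)\oplus\F^{B-X}$, and consequently
\begin{equation}\label{eq_guts}
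G(X):=\spn{X}\cap\spn{E-X}=H(X)\oplus H(E-X),\qquad r(X)=|B\cap X|+\dim H(E-X).
\end{equation}
The \emph{connectivity function} $\lambda(X):=\dim G(X)=\rank\Gamma[X,E-X]$ is symmetric and submodular. The matroid is
\emph{$3$-connected} if $\lambda(X)\ge\min\{|X|,|E-X|,2\}$ for all $X$. If it also has at least four elements, then all its
circuits and cocircuits have at least three elements. A set $X$ is \emph{$3$-separating} if $\lambda(X)\le2$. An
\emph{essential separation} is a partition $(X,E-X)$ with $\lambda(X)=2$ in which both sides have rank at least $4$.

\begin{lemma}\label{lem_uncross}
Let $X$ and $X'$ be $3$-separating sets of a $3$-connected matroid, with $|E-X'|\ge2$.
\begin{itemize}
\item[(i)] If $|X\cap X'|\ge2$, then $X\cup X'$ is $3$-separating.
\item[(ii)] If $|X'-X|\ge2$, then $X-X'$ is $3$-separating.
\end{itemize}
\end{lemma}
\begin{proof}
In (i) we have $\lambda(X\cap X')\ge2$, so $\lambda(X\cup X')\le2$ by submodularity. For (ii), apply (i) to $E-X$ and $X'$ and
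take the complement.
\end{proof}

The splits of $\Gamma$ are the $2$-separations of $M$. The split decomposition of Cunningham~\cite{Cunningham}, which can be
computed in linear time, therefore takes the following form.
\begin{theorem}[Dahlhaus~\cite{Dahlhaus}; Charbit, de Montgolfier and Raffinot~\cite{CMR}]\label{th_split}
Let $A$ be an $m\times n$ binary matrix with $\Gamma$ connected. In $O(mn)$ time one can compute a tree $\mathcal T$ and a
binary matrix $A_p$ for each node $p$, with $O(m+n)$ rows and columns in total, such that:
\begin{itemize}
\item[(i)] the rows and columns of $A_p$ are elements of $E$ and \emph{markers}, one for each edge of $\mathcal T$ at $p$;
every element occurs at one node, and every edge has a row marker at one end and a column marker at the other,
\item[(ii)] $M$ is the $2$-sum of the matroids of the $A_p$ along the markers, and
\item[(iii)] each $A_p$ has one row, or has one column, or is a standard matrix of a $3$-connected matroid with at least four
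elements.
\end{itemize}
\end{theorem}
\noindent
Fix a node $p$. An element at $p$ \emph{represents} itself. An element in a branch of $\mathcal T$ at $p$ \emph{represents}
the marker of that branch if it has a neighbour in $\Gamma$ outside the branch. By the definition of a $2$-sum, if a row $u$
and a column $v$ are not in a common branch, then $A[u,v]$ is the entry of $A_p$ at the places they represent, and it is $0$
if one of them represents nothing. In particular $A_p$ is a submatrix of $A$. Two traversals of $\mathcal T$ find a
representative of every marker. One traversal of a subtree containing $p$ determines what each of its elements represents
at $p$.

\subsection{Regular Matroids}
A binary matrix is \emph{regular} if its matroid is regular or, equivalently, if its ones can be signed so that it becomes
totally unimodular. Regularity is preserved by submatrices, transposition, $1$-sums and $2$-sums. We need three further
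results.

\begin{theorem}[Seymour~\cite{Seymour}]\label{th_seymour}
Let $M$ be a $3$-connected regular matroid.
\begin{itemize}
\item[(i)] If $\lambda(X)=2$ and $|X|,|E-X|\ge4$, and $T$ is the set of the three nonzero vectors of $G(X)$, then $X\cup T$
and $(E-X)\cup T$ are regular.
\item[(ii)] If $M$ is not graphic, not cographic and not isomorphic to $R_{10}$, then it has an essential separation.
\end{itemize}
\end{theorem}
\noindent
Part (i) holds because the two parts of a $3$-connected $3$-sum are isomorphic to minors of it. In (ii), $M$ has an
$R_{12}$-minor, and the $3$-separation of $R_{12}$ into two $6$-element sets, each of rank $4$, extends to a $3$-separation
of $M$; see also~\cite[Section 11.3]{Truemper98}.

\begin{theorem}[Brylawski~\cite{Brylawski}]\label{th_glue}
Let $E_1$ and $E_2$ be regular sets of binary vectors. If $\spn{E_1}\cap\spn{E_2}$ has dimension $2$ and its nonzero vectors
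belong to both sets, then $E_1\cup E_2$ is regular.
\end{theorem}

\begin{theorem}[Bixby and Wagner~\cite{BW}; Fujishige~\cite{Fujishige}]\label{th_realize}
Given a standard matrix of $M$, in $O(rN\log N)$ time one can find a graph with cycle matroid $M$ or determine that there is
none. The same holds for the dual of $M$.
\end{theorem}

The next lemma reduces total unimodularity to regularity. It is a fast form of the signing argument of Camion~\cite{Camion}.
\begin{lemma}\label{lem_sign}
Let $A$ be an $m\times n$ matrix with entries $0,\pm1$ whose support is regular. Whether $A$ is totally unimodular can be
decided in $O(mn)$ time.
\end{lemma}
\begin{proof}
We may assume that $m\le n$ and that the fundamental graph of the support is connected. In a totally unimodular matrix the
entries on any induced cycle sum to $0$ modulo $4$, since otherwise the cycle gives a submatrix of determinant $\pm2$.

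Take a breadth-first search tree. For distinct vertices $a,b$ in layer $i$, with parents $a',b'$, define a path $P(a,b)$. It
is $aa'b$ if $a'$ is adjacent to $b$. Failing that, it is $ab'b$ if $b'$ is adjacent to $a$. Otherwise it is $P(a',b')$
extended by $a$ and $b$. By induction $P(a,b)$ is induced and its interior lies in layers below $i$. Its sum modulo $4$ is
obtained in constant time from that of $P(a',b')$. We tabulate these sums, layer by layer, for the $O(m^2)$ pairs of rows.
The sum for any pair of columns is then available in constant time.

Let $vb$ be a non-tree edge with $v$ one layer above $b$, and let $a$ be the parent of $v$. Then $v$ and $P(a,b)$ form an
induced cycle. We test whether each of these cycles has sum $0$ modulo $4$, which is necessary for total unimodularity.
Suppose that they all do. Take a totally unimodular signing of the support, and scale its rows and columns by $\pm1$ so that
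it agrees with $A$ on the tree. The sign of $vb$ is determined by the other edges of its cycle, which are tree edges or join
lower layers. By induction on the layers, the signing equals $A$.
\end{proof}

\subsection{Rectangle Partitions}
A \emph{rectangle partition} of a binary matrix is a partition of its positions into sets $I\times J$, on each of which the
matrix is constant. Its \emph{load} is the largest number of rectangles that meet one row or one column. We store the lists
$I$ and $J$, so a partition of load $\ell$ has size $O(N\ell)$ if there are at most $N$ rows and $N$ columns. A matrix
\emph{has load} $\ell$ if it has a partition of load at most $\ell$.

Passing to a submatrix or repeating rows and columns does not increase the load. Adding any number of zero rows or zero
columns, or one arbitrary row or column, increases it by at most a constant. Placing two matrices side by side, or one above
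the other, at most adds their loads. These operations, and those of the next lemma, take time $O(N)$ times the resulting
bound on the load.

\begin{lemma}\label{lem_load}
Let $C$ be a binary matrix with at most $N$ rows and $N$ columns.
\begin{itemize}
\item[(i)] If the ones of every row are consecutive, then $C$ has load $O(\log N)$.
\item[(ii)] Suppose that $C$ has blocks $I_i\times J_i$ of load $\ell$, no two of which share a row or a column, and that
outside these blocks $C$ agrees with a matrix $C'$ of load $\ell'$. Then $C$ has load $\ell+O(\ell'\log N)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), cut each row into $O(\log N)$ dyadic intervals on which it is constant. Form one rectangle for each dyadic interval
and each value. Every column lies in $O(\log N)$ dyadic intervals.

For (ii), label the rows and columns of the $i$th block by $i$, and give every other row and column a label of its own. Write
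the labels as bit strings of a common length $O(\log N)$. For each string $s$, take the rows whose label starts with $s0$ and
the columns whose label starts with $s1$, and likewise with $0$ and $1$ exchanged. These rectangles partition the positions
outside the blocks, and every row or column meets $O(\log N)$ of them. Intersect them with the rectangles of $C'$.
\end{proof}

\begin{lemma}\label{lem_graphic}
Every full matrix of a graphic or cographic matroid has load $O(\log^2N)$. Given the graph and the basis, such a partition
can be found in $O(N\log^2N)$ time.
\end{lemma}
\begin{proof}
The identity matrix has load $O(\log N)$, and load is invariant under transposition. So it suffices to treat a matrix whose
rows are the edges of a tree $\tau$ and whose columns are paths of $\tau$. A single row has load $2$. Otherwise write $\tau$ as
the union of two subtrees $\tau_1,\tau_2$ that share one vertex $w$, each with at most two thirds of the edges. Let $Y$ be the
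set of paths with edges in both. If $w$ is expanded to a new edge that separates $\tau_1$ from $\tau_2$, then $Y$ and this edge
form a cocircuit, and the two subtrees carry the two classes of its bridges.

Deleting $Y$ leaves a block diagonal matrix with one block for each subtree, and we treat these blocks recursively. Each path
of $Y$ meets $\tau_i$ in a path that starts at $w$. Order $Y$ by the position of the other end in a depth-first search of
$\tau_i$ from $w$. Then every row of $\tau_i$ has consecutive ones in $Y$. By Lemma~\ref{lem_load}(i), each of the $O(\log N)$
levels of the recursion adds $O(\log N)$ to the load.
\end{proof}

\section{Decomposition}\label{sec_decomposition}
Throughout this section $M$ is a $3$-connected binary matroid with at least four elements. In Section~\ref{subsec_bridges} we
reduce the regularity of $M$ to that of the components of a complete system of bridges. In Section~\ref{subsec_cocircuits} we
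describe all essential separations by $O(r)$ digraphs. Section~\ref{subsec_complete} extracts from these digraphs either a
complete system or a balanced separation.

\subsection{Bridges}\label{subsec_bridges}
A \emph{bridge system} is a family $X_1,\ldots,X_k$, where $k\ge0$, of disjoint $3$-separating sets with
$|X_i|,|E-X_i|\ge4$. The sets $X_i$ are its \emph{bridges}. Let $T_i$ be the set of the three nonzero vectors of $G(X_i)$, and let
$E'=E-\bigcup_iX_i$. The \emph{core} $M_0$ and the \emph{components} $M_1,\ldots,M_k$ are the sets of vectors
\[
M_0=E'\cup T_1\cup\cdots\cup T_k,\qquad M_i=X_i\cup T_i .
\]
Note that $M_i$ is the core of the system with the single bridge $E-X_i$. Note also that $M_0\subseteq\spn{E-X_i}$ for every
$i$, because $T_j\subseteq\spn{X_j}$ for $j\ne i$.

\begin{lemma}\label{lem_lift}
Let $(P,Q)$ be a partition of $M_0$, and let $G=\spn{P}\cap\spn{Q}$. There is a partition $(\hat P,\hat Q)$ of $E$, with every
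bridge inside one side, such that $\spn{\hat P}\cap\spn{\hat Q}\subseteq G$ and
\[
P-G\subseteq(\hat P\cap E')\cup\bigcup_{X_i\subseteq\hat P}T_i,\qquad
Q-G\subseteq(\hat Q\cap E')\cup\bigcup_{X_i\subseteq\hat Q}T_i .
\]
\end{lemma}
\begin{proof}
Two vectors of $T_i$ lie on the same side, so $T_i\subseteq\spn{P}$ or $T_i\subseteq\spn{Q}$. Let $I$ be the set of those $i$
with $T_i\subseteq\spn{P}$. Put $\hat P=(P\cap E')\cup\bigcup_{i\in I}X_i$ and $\hat Q=E-\hat P$. The two displayed inclusions
hold because $P-G$ avoids $\spn{Q}$ and $Q-G$ avoids $\spn{P}$.

A vector $z\in\spn{\hat P}\cap\spn{\hat Q}$ can be written as
\[
z=p+\sum_{i\in I}z_i=q+\sum_{i\notin I}z_i\qquad(p\in\spn{P},\ q\in\spn{Q},\ z_i\in\spn{X_i}).
\]
For each $i$, every term other than $z_i$ in the second equality lies in $\spn{E-X_i}$. Hence $z_i\in G(X_i)=\spn{T_i}$. The
first expression now shows that $z\in\spn{P}$, and the second that $z\in\spn{Q}$.
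\end{proof}

\begin{lemma}\label{lem_parts}
The core and the components are $3$-connected, and $M$ is regular if and only if they are all regular.
\end{lemma}
\begin{proof}
For the first statement it is enough to consider the core. Suppose that $(P,Q)$ is a partition of $M_0$ with
$g:=\dim G\le1$ and $|P|,|Q|>g$. Then $\lambda(\hat P)\le g$, so we may assume that $|\hat P|\le g$. Thus $\hat P$ contains no
bridge, and $P-G\subseteq\hat P$. Since $G$ has exactly $g$ nonzero vectors, $P-G$ is not empty. So $\hat P=\{e\}$ with
$e\notin G$, and therefore $e\notin\spn{\hat Q}$. This makes $e$ a coloop of $M$, a contradiction.

Suppose that $M$ is regular, and add $T_1,\ldots,T_k$ to $E$ one at a time. Each of these matroids is simple and is spanned by
$E$, so it is $3$-connected. The spaces $G(X_i)$ do not change. By Theorems~\ref{th_seymour}(i) and~\ref{th_glue} each step
preserves regularity, and the last matroid contains $M_0,\ldots,M_k$.

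Conversely, suppose that $M_0,\ldots,M_k$ are regular. The set $M_0\cup\cdots\cup M_{i-1}$ contains $T_i$ and lies in
$\spn{E-X_i}$, so its span meets $\spn{M_i}$ exactly in $G(X_i)$. By Theorem~\ref{th_glue} and induction,
$M_0\cup\cdots\cup M_k$ is regular, and it contains $E$.
\end{proof}

Define the \emph{weight} of a set $L\subseteq E$ by
\[
w(L)=|L\cap E'|+3\,|\{i: X_i\subseteq L\}| .
\]
The weight is monotone and is at most $|L|$. A bridge system is \emph{complete} if every essential separation of $M$ has a side
of weight at most $3$.

\begin{theorem}\label{th_decomposition}
Let $M$ be a $3$-connected binary matroid with a complete bridge system. Then $M$ is regular if and only if:
\begin{itemize}
\item[(i)] the core is graphic, cographic or isomorphic to $R_{10}$, and
\item[(ii)] every component is regular.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem_parts} and Theorem~\ref{th_seymour}(ii), it suffices to show that $M_0$ has no essential separation. Suppose
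that $(P,Q)$ is one, and apply Lemma~\ref{lem_lift}. The space $\spn{Q}$ has codimension $r(P)-2\ge2$ in $\spn{M_0}$, so two
distinct hyperplanes of $M_0$ contain $Q$. Their complements are distinct cocircuits inside $P-G$, each with at least three
elements. Hence $|P-G|\ge4$, and so $w(\hat P)\ge4$. In the same way $w(\hat Q)\ge4$.

Both sides of $(\hat P,\hat Q)$ thus have at least four elements, so $\lambda(\hat P)\ge2$ and $G(\hat P)=G$. Therefore
$\spn{\hat P}$ contains $G$. It also contains $P-G$, so $r(\hat P)\ge r(P)\ge4$. Likewise $r(\hat Q)\ge4$. We have found an
essential separation of $M$ with both sides of weight at least $4$, contrary to completeness.
\end{proof}

We next describe the matrices of these pieces. Choose a basis $B_i$ of each space $H(X_i)$. By~\eqref{eq_guts} we have
$B_i\subseteq T_i$. Since $M_0\subseteq\spn{E-X_i}$ for every $i$, the core lies in $\F^{B\cap E'}\oplus\bigoplus_iH(X_i)$. Hence
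\[
B_0=(B\cap E')\cup B_1\cup\cdots\cup B_k
\]
is a basis of $M_0$. Let $R_0$ be the full matrix for this basis. A second basis is obtained by replacing each $B_i$ of the
form $\{g,g'\}$ by $\{g+g',g'\}$; let $R_0'$ be its full matrix. The full matrix $R_i$ of $M_i$ is defined as $R_0$ is, with
$M_i$ regarded as a core.

\begin{lemma}\label{lem_matrices}
The matrices $R_0,R_0',R_1,\ldots,R_k$ can be computed in $O(rN)$ time, and the following hold.
\begin{itemize}
\item[(i)] $r(M_0)+\sum_{i\geq 1}(r(M_i)-2)=r$.
\item[(ii)] $R[B\cap E',E']$ is a submatrix of $R_0$, and $R[B\cap X_i,X_i]$ is a submatrix of $R_i$.
\item[(iii)] The standard matrix of a component is a submatrix of $A$ with at most five rows and columns added. If $k=1$,
the same is true of the core.
\item[(iv)] Outside the blocks $(B\cap X_i)\times X_i$, the matrix $R$ agrees with a matrix obtained by placing $R_0$ above
$R_0'$ and then deleting and repeating rows and columns and adding zero rows and columns.
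\end{itemize}
\end{lemma}
\begin{proof}
The spaces $H(X_i)$ and $H(E-X_i)$ have dimension at most $2$. They are found in time $O(|B\cap X_i|N+r|X_i|)$, and these
times sum to $O(rN)$. Each vector is then expressed in the new basis in $O(r)$ time, and repeated vectors are removed by radix
sorting. Part (i) follows from~\eqref{eq_guts}. Parts (ii) and (iii) hold because the change of basis leaves the coordinates in
$B\cap E'$ as they are, and each bridge contributes at most two new rows and three new columns.

For (iv), put $e^0=e$ for $e\in E'$. For $e\in X_i$, let $e^0$ be the projection of $e$ to the coordinates in $B-X_i$, which
lies in $H(E-X_i)\subseteq T_i\cup\{0\}$. Thus $e^0\in M_0\cup\{0\}$ in all cases, and outside the blocks $R[b,e]$ is the $b$th
coordinate of $e^0$. Consider this coordinate as a linear function on $\spn{M_0}$. If $b\in E'$, it is the row $b$ of $R_0$. If
$b\in X_i$, it is a linear combination of the rows of $R_0$ indexed by $B_i$. So it is zero, or a row of $R_0$, or the sum of the
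rows $g$ and $g'$ of $R_0$. This sum is the row $g'$ of $R_0'$.
\end{proof}

\subsection{Cocircuits and Separations}\label{subsec_cocircuits}
A \emph{seed} is a quadruple $(x,x',y,y')$ of distinct elements in which $xy$ is an edge of $\Gamma$. It \emph{captures} a set
$X$ if $X$ is $3$-separating, $x,x'\in X$ and $y,y'\notin X$. The vertex $x$ and its neighbours form a fundamental cocircuit of
$M$ or of its dual, and this cocircuit crosses every captured set. We first show that few seeds are needed, and then determine
the sets captured by one seed.

\subsubsection{Choosing the Seeds}
\begin{lemma}\label{lem_seeds}
In $O(rN)$ time one can find at most $18r$ seeds such that every essential separation has a side captured by one of them.
\end{lemma}
\begin{proof}
Fix three elements. Every separation has a side that avoids two of them. It is therefore enough to find, for two given
elements $\rho$ and $\rho'$, at most $6r$ seeds that capture every set $X\subseteq E-\{\rho,\rho'\}$ with $\lambda(X)=2$ and
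$r(X)\ge4$.

Take a spanning tree of $\Gamma$ rooted at $\rho$, and write $v^-$ for the parent of $v$. Fix an order of the columns of $A$.
The rows of $A$ are distinct, because $M$ has no series pair, and we sort them lexicographically. List the pairs $(x,x')$ with
$x\ne\rho$ that are of one of the following types:
\begin{itemize}
\item[(a)] $x$ is the parent of $x'$, and $x'$ is a row or the parent of a row;
\item[(b)] $x$ is a row and, for some row $v'$ next to $x$ in the sorted order, $x'$ is either $v'$ or the first column in which
$x$ and $v'$ differ.
\end{itemize}
There are at most $2r+4r$ such pairs, and they are found in $O(rN)$ time. For each pair put $y=x^-$, choose
$y'\in\{\rho,\rho'\}-\{y\}$, and keep the quadruple if its elements are distinct. We must show that some listed pair has
$x,x'\in X$ and $x^-\notin X$.

Suppose that some row $v\in X$ has $v^-\in X$. Follow the tree from $v$ towards $\rho$, and let $x'$ and $x$ be the last two
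vertices met before the path first leaves $X$. Then $(x,x')$ is a suitable pair of type (a).

We may now assume that every row in $X$ has its parent outside $X$. In particular every such row is nonzero on the columns
outside $X$. Let $\alpha=\dim H(X)$ be the rank of the rows in $X$ on the columns outside $X$, and let $\beta=\dim H(E-X)$ be the
rank of the rows outside $X$ on the columns in $X$. Then $\alpha+\beta=2$, and by~\eqref{eq_guts} the set $X$ contains at least
$4-\beta\ge2$ rows. Hence $\alpha\ge1$. We claim that there are rows $u,v\in X$, first differing in a column $\delta\in X$, such that
\begin{equation}\label{eq_star}
\text{every row that agrees with $v$ in all columns up to and including $\delta$ lies in $X$.}
\end{equation}

\noindent{\bf Case 1:} $\alpha=2$ and $\beta=0$. The set $X$ has at least four rows, and these have at most three different
restrictions to the columns outside $X$. So two of them, $u$ and $v$, agree outside $X$, and the first column $\delta$ in which
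they differ lies in $X$. Name them so that $A[v,\delta]=1$. Every row outside $X$ is zero in $\delta$, which gives~\eqref{eq_star}.

\noindent{\bf Case 2:} $\alpha=\beta=1$. The set $X$ has at least three rows, and they all agree outside $X$. On the columns in
$X$, each row outside $X$ equals either zero or a fixed nonzero vector $\pi$. Let $c$ be the first column in which $\pi$ is
nonzero. Choose two rows $u,v\in X$ that agree in $c$, and let $\delta$ be the first column in which they differ. Then
$\delta\in X$ and $\delta\neq c$. Consider the rows outside $X$ that agree with $u$ and $v$ before $\delta$. They all have the same
entry in $\delta$. Indeed, if $\delta$ precedes $c$ this entry is zero, and otherwise it is determined by their common entry in $c$.
Name $u$ and $v$ so that none of these rows agrees with $v$ in $\delta$. Again~\eqref{eq_star} holds.

Let $v'$ be the row next to $v$ in the sorted order, in the direction of $u$. It agrees with $v$ before $\delta$. If it also
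agrees with $v$ in $\delta$, then $v'\in X$ by~\eqref{eq_star}. If not, then $\delta$ is the first column in which $v$ and $v'$
differ. So $(v,v')$ or $(v,\delta)$ is a pair of type (b) inside $X$, and $v^-\notin X$.
\end{proof}

\subsubsection{The Separations of a Seed}
Fix a seed $(x,x',y,y')$, and put $V=E-\{x,y\}$. We eliminate the cocircuit of $x$ by defining the $V\times V$ matrix
\[
D[u,v]=\Gamma[u,v]+\Gamma[u,y]\,\Gamma[x,v].
\]
It agrees with $\Gamma$ whenever $v$ is outside that cocircuit. Like $\Gamma$, it vanishes when $u$ and $v$ are both rows or both
columns. For $Z\subseteq V$, a pivot on the entry $\Gamma[x,y]$ gives
\begin{equation}\label{eq_pivot}
\lambda(Z\cup\{x\})=1+\rank D[Z,V-Z].
\end{equation}

Regard $D$ as a digraph, and let $d(v)$ be the distance from $x'$ to $v$, possibly infinite. If $y'$ were not reachable from
$x'$, then~\eqref{eq_pivot}, applied to the reachable set, would contradict $3$-connectivity. Let $x'=p_0,p_1,\ldots,p_t=y'$ be a
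shortest path. Put $f(v)=D[p_{d(v)-1},v]$ if $1\le d(v)\le t$, and $f(v)=0$ otherwise. Let $g(u)$ be the largest $i\ge1$ with
$D[u,p_i]=1$, and let $g(u)=0$ if there is no such $i$. Define a digraph $\Delta$ on $V$ with the following arcs:
\begin{itemize}
\item[(1)] $v\to p_0$ and $p_t\to v$, for all $v$;
\item[(2)] $p_i\to p_{i-1}$ for $i\ge1$, and $p_i\to v$ whenever $d(v)=i$;
\item[(3)] $u\to p_{g(u)-1}$ whenever $g(u)\ge1$;
\item[(4)] $u\to v$ whenever $d(v)>g(u)$ and $D[u,v]=1$;
\item[(5)] $u\to v$ whenever $d(v)=g(u)\ge1$ and $D[u,v]\ne f(v)$.
\end{itemize}
A set of vertices is \emph{closed} if no arc of $\Delta$ leaves it.

\begin{lemma}\label{lem_digraph}
The seed captures exactly the sets $Z\cup\{x\}$ in which $Z$ is closed and $\emptyset\ne Z\ne V$.
\end{lemma}
\begin{proof}
A set $Z$ with $\emptyset\ne Z\ne V$ is closed under the arcs (1) if and only if $p_0\in Z$ and $p_t\notin Z$. By~\eqref{eq_pivot}, we
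must show that such a set is closed under (2)--(5) if and only if $D[Z,V-Z]$ has rank at most $1$.

Suppose that the rank is at most $1$. The path leaves $Z$, so the ones of $D[Z,V-Z]$ form a nonempty rectangle $I\times J$. Let
$j$ be the least distance of a vertex of $I$. Every path from $p_0$ to $V-Z$ uses an arc from $I$ to $J$. Hence all vertices of $J$
have distance exactly $j+1$, and all vertices outside $Z$ have distance at least $j+1$. In particular the path $p_0,\ldots,p_t$
leaves $Z$ only by the arc $p_jp_{j+1}$, so $p_i\in Z$ if and only if $i\le j$. It follows that $Z$ is closed under (2).

Let $u\in Z$. If $u\in I$ then $g(u)=j+1$, and otherwise $g(u)\le j$. This gives closure under (3). Now let $v\notin Z$. If
$D[u,v]=1$, then $d(v)=j+1=g(u)$, so there is no arc (4) from $u$ to $v$. If $d(v)=g(u)$, then both equal $j+1$ and $u\in I$. Since
$p_j\in I$ as well, $D[u,v]=D[p_j,v]=f(v)$, so there is no arc (5) from $u$ to $v$.

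Conversely, let $Z$ be closed. By (2) it meets the path in $p_0,\ldots,p_j$ for some $j<t$, and every $v\notin Z$ has
$d(v)\ge j+1$. Let $u\in Z$. By (3) we have $g(u)\le j+1$. If $g(u)\le j$, then by (4) the row $u$ of $D[Z,V-Z]$ is zero. If
$g(u)=j+1$, then by (4) and (5) its entry at $v$ is $f(v)$ when $d(v)=j+1$ and is zero otherwise. All nonzero rows are therefore equal.
\end{proof}

The digraph $\Delta$ may be dense. A rectangle partition allows us to search it without listing its arcs.

\begin{lemma}\label{lem_search}
Let $N\ge100$, and let $A$ be given together with a rectangle partition of load $\ell$. For any seed one can find, in
$O(N\ell)$ time, either
\begin{itemize}
\item[(i)] a $3$-separating set $X$ with $N/10\le|X|\le9N/10$, or
\item[(ii)] at most two $3$-separating sets, each with fewer than $N/4$ elements, such that for every captured set $X$ one of them
contains $X$ or $E-X$.
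\end{itemize}
\end{lemma}
\begin{proof}
Take the rectangles of $A$ and of its transpose, restrict them to $V$, and split each according to the values $\Gamma[u,y]$ and
$\Gamma[x,v]$. We obtain rectangles of total size $O(N\ell)$, on each of which $D$ is constant. They cover all pairs $(u,v)$ that
consist of a row and a column, in either order. A breadth-first search of $D$ scans each rectangle $I\times J$ of ones only once,
when the first vertex of $I$ is processed. This gives $d$ and the path, and $f$ is then read from $A$. To compute $g$, find for each
rectangle of ones the last vertex of the path in $J$, and report it to the members of $I$.

There are $O(N)$ arcs of types (1)--(3). Each arc (4) or (5) joins a row and a column; for (5) this is because the parity of $d(v)$
determines whether $v$ is a row. So these arcs lie in the rectangles. In every rectangle $I\times J$, sort $I$ by $g$, and sort $J$
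into classes according to the pair $(d,f)$. One bucket sort does this for all rectangles together. The heads in $J$ of the arcs (4)
and (5) from a vertex $u\in I$ form at most one class, together with at most one final segment of classes. Introduce an auxiliary
vertex for each class, with arcs to its members. Introduce another for each final segment, with arcs to its first class and to the
next final segment. Each $u\in I$ then needs at most two arcs. The resulting digraph has size $O(N\ell)$, and it defines the same
reachability relation on $V$ as $\Delta$.

We can thus compute the strong components of $\Delta$ and order them so that every initial segment is closed. Suppose that each has
at most $3N/4$ vertices. The first initial segment $Z$ with $|Z|\ge N/10$ has $|Z|<17N/20$, and by Lemma~\ref{lem_digraph} the set
$X=Z\cup\{x\}$ satisfies (i).

Otherwise some strong component $K$ has more than $3N/4$ vertices. Let $Z_1$ be the set of vertices that cannot reach $K$, and let
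$Z_2$ be the set of vertices that can be reached from $K$. Both are closed, and every closed set is contained in $Z_1$ or contains
$Z_2$. We return $Z_1\cup\{x\}$ if $Z_1\ne\emptyset$, and $E-(Z_2\cup\{x\})$ if $Z_2\ne V$. These sets avoid $K$, and by
Lemma~\ref{lem_digraph} they satisfy (ii).
\end{proof}

\subsection{Complete Systems}\label{subsec_complete}
\begin{theorem}\label{th_dichotomy}
Let $M$ be a $3$-connected binary matroid with $N\ge100$, given by a standard matrix and a rectangle partition of it of load $\ell$.
In $O(rN\ell)$ time one can find either
\begin{itemize}
\item[(i)] a $3$-separating set $X$ with $N/10\le|X|\le9N/10$, or
\item[(ii)] a complete bridge system in which every bridge has fewer than $N/4$ elements.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem_search} to each seed of Lemma~\ref{lem_seeds}. We may assume that its first outcome never occurs. Let
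$\mathcal L$ be the list of the $O(r)$ sets returned, with those of rank at most $3$ discarded. Only sets with at most seven
elements can have such a rank, so this test takes $O(r)$ time per set. Every essential separation has a side contained in a member
of $\mathcal L$.

Two distinct maximal members $L,L'$ of $\mathcal L$ share at most one element. Otherwise $L\cup L'$ is $3$-separating by
Lemma~\ref{lem_uncross}(i). It has rank at least $4$ and fewer than $N/2$ elements, so it is a side of an essential separation. The
other side is too large to lie in a member of $\mathcal L$. Hence $L\cup L'$ lies in a member, contrary to maximality.

Process the members in order of non-increasing size. When $L$ is processed, remove from it the bridges chosen so far. If at least
four elements remain, choose them as a new bridge $X_j$, and write $L_j=L$. This takes $O(rN)$ time in all. Once $L$ has been
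processed, at most three of its elements lie in no bridge. It follows that $L_1,L_2,\ldots$ are distinct maximal members of
$\mathcal L$.

The set $X_j$ is obtained from $L_j$ by removing $X_1,\ldots,X_{j-1}$ in turn. Each of these has at least three elements outside
$L_j$. By Lemma~\ref{lem_uncross}(ii) every removal leaves a $3$-separating set, so we have constructed a bridge system.

To prove completeness, it suffices to show that $w(L)\le3$ for every $L\in\mathcal L$. If $L$ contains no bridge, then
$w(L)=|L\cap E'|\le3$. Suppose that $L$ contains $X_j$. A maximal member containing $L$ shares at least four elements with $L_j$, so
it is $L_j$. Thus $L$ contains no other bridge, and $L\cap E'\subseteq L_j\cap E'=\emptyset$. Hence $w(L)=3$.
\end{proof}

\section{Recognition}\label{sec_recognition}
The results above need a rectangle partition as input. We now show that they also produce one, whose load does not depend on the
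load of the partition given. This is what allows the two halves of a matrix to supply the partition for the whole.

\begin{lemma}\label{lem_3conn}
Let $M$ be a $3$-connected binary matroid with at least four elements, given by a standard matrix and a rectangle partition of it
of load $\ell$. In $O(rN(\ell+\log^4N)\log N)$ time one can decide whether $M$ is regular and, if it is, find a partition of its
full matrix of load $O(\log^4N)$.
\end{lemma}
\begin{proof}
The algorithm is recursive. A matroid with fewer than $100$ elements is treated exhaustively and has constant load. To any other we
apply Theorem~\ref{th_dichotomy}.

In outcome (i) we form the system with the single bridge $X$, and recurse on its core and its component. In outcome (ii) we use
Theorem~\ref{th_realize} to test whether the core is graphic, cographic or isomorphic to $R_{10}$. We reject if it is not, and
otherwise we recurse on the components. By Lemma~\ref{lem_parts} and Theorem~\ref{th_decomposition}, the recursive calls are made on
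$3$-connected matroids with at least four elements, and the answer is correct.

A call on $N'\ge100$ elements generates calls on at most $9N'/10+3\le0.93N'$ elements, so the depth is $O(\log N)$. By
Lemma~\ref{lem_matrices}(iii), each call inherits a partition from its parent with a constant increase in load. All calls therefore
have partitions of load $\ell+O(\log N)$.

Suppose that $M$ is regular. We construct the new partitions on returning from the recursion. In outcome (i), the two diagonal blocks
of the full matrix are submatrices of the full matrices of the two children, by Lemma~\ref{lem_matrices}(ii). The other two blocks
have rank at most $2$, and hence constant load. In outcome (ii), the matrices $R_0$ and $R_0'$ have load $O(\log^2N)$, by
Lemma~\ref{lem_graphic} or because the core is $R_{10}$. By Lemma~\ref{lem_matrices}(ii) and (iv) and Lemma~\ref{lem_load}(ii), the
load of the full matrix exceeds the largest load of a child by $O(\log^3N)$. The final load is thus $O(\log^4N)$.

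A call of rank $r'$ takes $O(r'N(\ell+\log^4N))$ time, apart from its recursive calls. By Lemma~\ref{lem_matrices}(i), the sum of
$r'-2$ over the calls at a given depth is at most $r-2$. Since $r'\ge3$ in every call, the ranks at a given depth sum to at most
$3r$. The time bound follows.
\end{proof}

\begin{lemma}\label{lem_general}
There is an absolute constant $c$ with the following property. Given an $m\times n$ binary matrix $A$ and a rectangle partition of
it of load $\ell$, one can decide in $O(mn(\ell+\log^6N)\log N)$ time, where $N=m+n$, whether $A$ is regular and, if it is, find a
partition of $A$ of load at most $c\log^6N$.
\end{lemma}
\begin{proof}
By transposition we may assume that $m\le n$. The connected components of $\Gamma$ are treated separately, and their partitions are
combined by Lemma~\ref{lem_load}(ii) with $C'=0$. So assume that $\Gamma$ is connected, and apply Theorem~\ref{th_split}.

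The matrix $A$ is regular if and only if every $A_p$ is regular. Those with one row or one column are regular and have load $2$.
Each of the others is a submatrix of $A$, so it inherits a partition of load $\ell$, and we apply Lemma~\ref{lem_3conn} to it. If $A_p$
has $m_p$ rows, then $\sum_p(m_p-1)=m-1$ by Theorem~\ref{th_split}(i). The matrices with at least two rows therefore have at most
$2m$ rows in total. Since $N\le2n$, the total time is within the stated bound.

Suppose that every $A_p$ is regular, so that each now has a partition of load $O(\log^4N)$. Choose a node $p$ such that each branch at
$p$ has at most half of the nodes of $\mathcal T$. The elements of each branch define a block of $A$. As noted after
Theorem~\ref{th_split}, outside these blocks $A$ agrees with a matrix obtained from $A_p$ by repeating rows and columns and adding zero
rows and columns. The same description applies within each block, with its branch in place of $\mathcal T$, and we continue
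recursively. There are $O(\log N)$ levels. By Lemma~\ref{lem_load}(ii), each adds $O(\log^5N)$ to the load, and the construction takes
$O(N\log^6N)$ time.
\end{proof}

The main result now follows by halving the matrix.

\begin{theorem}\label{th_main}
There is a deterministic algorithm which, in $O(mn\log^8(m+n))$ time, decides:
\begin{itemize}
\item[(i)] whether the matroid represented by $[I\,|\,A]$ is regular, for an $m\times n$ binary matrix $A$, and
\item[(ii)] whether an $m\times n$ integer matrix is totally unimodular.
\end{itemize}
\end{theorem}
\begin{proof}
Let $N=m+n$. For (i) we describe a procedure that, given a submatrix of $A$, either reports that it is not regular or returns a
partition of it of load at most $c\log^6N$. A single entry needs no work. Any other submatrix is cut into two halves, by halving the
larger of its two dimensions, and the procedure is applied to both halves. If one of them is not regular, then neither is the
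submatrix. Otherwise their partitions together form a partition of load at most $2c\log^6N$, and we apply Lemma~\ref{lem_general}.

For an $a\times b$ submatrix this last step takes $O(ab\log^7N)$ time. The submatrices at one depth of the recursion are disjoint,
and the depth is $O(\log N)$. The total time is therefore $O(mn\log^8N)$.

For (ii), reject if some entry is not $0$ or $\pm1$. Otherwise apply (i) to the support, and reject if it is not regular. If it is
regular, apply Lemma~\ref{lem_sign}.
\end{proof}

When the matrix is regular, the last application of Lemma~\ref{lem_general} also decomposes its matroid into graphic pieces,
cographic pieces and pieces of bounded size, within the same time. We have not tried to minimize the power of the logarithm. The
bound is nearly linear in the number of entries of the matrix, and our argument does not give a bound that is nearly linear in the
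number of nonzero entries.

\end{document}
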